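\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\An}{\mathbf{A}}
\newcommand{\Sy}{\mathbf{S}}
\newcommand{\dn}{d_{\n}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ad}{\operatorname{Ad}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title[$L^p$-cohomology of Heintze groups]{Torsion, vanishing and undecidability in the $L^p$-cohomology of Heintze groups}
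\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every Heintze group $N\rtimes_\alpha\R$, every degree $k$ and every $1<p<\infty$, we characterize when the $L^p$-cohomology is Hausdorff in terms of the irreducible unitary representations of $N$. The answer can change only at finitely many exponents, which are read off from $H^{k-1}(\n)$. A second criterion characterizes vanishing whenever the next degree is Hausdorff. As an application we find all the degrees and exponents for which a rank one symmetric space has torsion.

In contrast, we show that vanishing in general is algorithmically undecidable. For instance, there is a polynomial family of Heintze groups $G_a$, with $\alpha$ fixed, such that $G_a$ carries a non-zero $L^2$ harmonic $3$-form exactly when $a$ is a prime number.
\end{abstract}

\maketitle

\section{Introduction}

The $L^p$-cohomology $L^pH^k(M)$ of a Riemannian manifold $M$ is the cohomology of the Banach complex of forms $\omega\in L^p$ with $d\omega\in L^p$. The closure of zero in $L^pH^k(M)$ is called its \textit{torsion}. For uniformly contractible manifolds of bounded geometry, the vanishing of the cohomology and the vanishing of the torsion are quasi-isometry invariants. A basic problem, studied in depth by Pansu, is to compute them for homogeneous manifolds of negative curvature. By \cite{He} these are the \textit{Heintze groups} $G=N\rtimes_\alpha\R$, where $N$ is a simply connected nilpotent Lie group and $\alpha$ is a derivation of its Lie algebra $\n$ with spectrum in the right half-plane. Up to a biLipschitz diffeomorphism one may assume that the eigenvalues of $\alpha$ are real (see \cite{Cor}), and we always do so. We do not assume that $\alpha$ is diagonalizable. Put $Q=\mathrm{tr}(\alpha)$.

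In degree one the problem is solved \cite{Pa07,CT}. In higher degrees the model result concerns abelian $N$.

\begin{theorem}[\cite{Pa08}]\label{Pansu}
Let $G=\R^n\rtimes_\alpha\R$, where $\alpha$ has eigenvalues $\lambda_1\leq\cdots\leq\lambda_n$, and let $2\leq k\leq n$. The supremum of the exponents $p$ for which $L^pH^k(G)\neq0$ is $Q/(\lambda_1+\cdots+\lambda_{k-1})$.
\end{theorem}

Pansu also found whole intervals of torsion for such groups, and used them to bound curvature pinching. Sequeira \cite{Se} obtained the exponents of Theorem \ref{Pansu} from a relative version of the cohomology, in which non-zero classes are easier to build. For non-abelian $N$, the cohomology can be moved to a complex of Besov type on $N$ for all but finitely many $p$ \cite{PaS,Pa08,BR2}, and there are sufficient conditions for vanishing and non-vanishing \cite{Pa08,BR1}. Real and complex hyperbolic spaces are described in detail in \cite{Pa08,BR2}. To our knowledge, no necessary and sufficient condition was available for general $N$ in higher degrees, and the torsion of the quaternionic and octonionic hyperbolic spaces had not been determined.

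We need some notation to state our results. Let $\Lambda^k=\Lambda^k\n^*\otimes\C$, with the Chevalley--Eilenberg differential $\dn$. The transpose of $\alpha$ extends to a derivation of $\Lambda$, still denoted by $\alpha$, which commutes with $\dn$. Its eigenvalues are called \textit{weights}. We write $\Lambda_w$ for the generalized eigenspaces, $\Lambda_{>s}=\bigoplus_{w>s}\Lambda_w$, and
$$W_k=\{\text{eigenvalues of }\alpha\text{ on }H^k(\n)\}.$$
Fix a basis $X^1,\ldots,X^n$ of $\n$, with dual basis $\theta_1,\ldots,\theta_n$. For every $\n$-module $V$ we have the \textit{truncated complex}
$$C_s^*(V)=\Lambda^*_{>s}\otimes V,\qquad d=\dn\otimes 1+\sum_i(\theta_i\wedge\cdot)\otimes X^i.$$
We use it when $V=\pi^\infty$ is the Fr\'echet space of smooth vectors of a unitary representation $(\pi,\mathcal H_\pi)$ of $N$. We also use it when $V=\Sc_0$ is the space of Schwartz functions on $N$ that are orthogonal to all polynomials, with $\n$ acting by left convolution. If $\omega$ is a cocycle of $C_s^*(\Sc_0)$ and $\xi\in\mathcal H_\pi$, then $\pi(\omega)\xi$ is a cocycle of $C_s^*(\pi^\infty)$. We call a cocycle \textit{liftable} if it belongs to the closed span of these. Let $\widehat N_*$ be the set of classes of non-trivial irreducible unitary representations of $N$.

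\begin{theorem}\label{Main}
Let $G=N\rtimes_\alpha\R$ be a Heintze group, $k\geq1$, $1<p<\infty$ and $s=Q/p$.
\begin{enumerate}
\item[(i)] $L^pH^k(G)$ is Hausdorff if and only if $s\notin W_{k-1}$ and, for every $\pi\in\widehat N_*$, all cocycles in $C^{k-1}_s(\pi^\infty)$ are liftable.
\item[(ii)] We have both $L^pH^k(G)=0$ and $L^pH^{k+1}(G)$ Hausdorff if and only if $s\notin W_{k-1}\cup W_k$ and $H^k\bigl(C_s^*(\pi^\infty)\bigr)=0$ for every $\pi\in\widehat N_*$.
\item[(iii)] The set of exponents $p$ for which $L^pH^k(G)$ is Hausdorff is a union of connected components of $\{p\in(1,\infty):Q/p\notin W_{k-1}\}$.
\end{enumerate}
\end{theorem}

Theorem \ref{Pansu} then extends to all Heintze groups, with the exponent $Q/\min W_{k-1}$ (Corollary \ref{Last}). We can also verify the lifting condition for all symmetric spaces of rank one at once.

\begin{theorem}\label{RankOne}
Let $M=N\rtimes_\alpha\R$ be a real, complex, quaternionic or octonionic hyperbolic space, $k\geq 1$ and $1<p<\infty$. Then $L^pH^k(M)$ has non-zero torsion if and only if $Q/p\in W_{k-1}$.
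\end{theorem}

Here the sets $W_j$ are given by Kostant's theorem \cite{Ko61}. For example, the quaternionic hyperbolic space of real dimension $4m$, $m\geq2$, has $Q=4m+2$. In this case $W_j$ consists of $j$ if $j\leq 2m-2$, of $j+1$ if $m\leq j\leq 2m-1$, of $j+2$ if $2m\leq j\leq 3m-1$, and of $j+3$ if $2m+1\leq j\leq 4m-1$. It has two elements when two of these ranges overlap.

Theorem \ref{Main} does not settle vanishing in degree $k$ when this degree is Hausdorff and degree $k+1$ has torsion. The known examples suggest looking for a formula in terms of $\alpha$ and $\n$. Our last result shows that no computable formula exists.

\begin{theorem}\label{Diophantine}
Let $1<p<\infty$, $k\geq3$, and let $A\subset\Z$ be recursively enumerable. There are nilpotent Lie algebra structures $\n_a$, $a\in\R$, on a fixed space $\R^n$, with structure constants in $\mathbb Q[a]$, and a positive diagonal matrix $\alpha$ which is a derivation of all of them, such that the groups $G_a=N_a\rtimes_\alpha\R$ satisfy
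$$L^pH^k(G_a)\neq0\iff a\in A.$$
All the spaces $L^pH^k(G_a)$ are Hausdorff, and $\alpha$ is rational if $p$ is. For $k=2$ the same holds for some rational exponent $p$ depending on $A$.
\end{theorem}

Take $A$ non-recursive, and fix a rational $p$ and $k\geq 3$. Then no algorithm decides from rational data $(\n,\alpha)$ whether $L^pH^k(G)$ is zero. For $p=2$ this says that the existence of a non-zero $L^2$ harmonic $3$-form on a homogeneous manifold of negative curvature is undecidable. For an undecidability result on the $\ell^2$-cohomology of covers of finite complexes, see \cite{Gr}.

The proof of Theorem \ref{Main} replaces the de Rham complex by a complex of convolution operators on the group $N\rtimes\Z$. These belong to an algebra in which having closed range does not depend on the exponent, and in which a change of $s$ is an automorphism. This reduces the problem to Hilbert spaces, where representation theory applies. The analytic results are relatives of the inversion theorems and the Rockland theorem on homogeneous groups \cite{CG,CGGP,HN}, and of their use for complexes in \cite{Ru,DH}. We prove them here because we need non-diagonalizable dilations and operators that are not hypoelliptic. Theorem \ref{Diophantine} is proved by encoding a differential operator on a Heisenberg group in the bracket of $\n$.

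\subsection{Notation and conventions}

Functions and forms have complex coefficients. We write $f\preceq g$ when $f\leq Cg$ for some constant $C$. We identify $N$ with $\n$ by the exponential map and put $\delta_t=e^{t\alpha}$, so that the product of $G$ is $(x,t)(y,u)=(x\,\delta_ty,t+u)$. The measure $dx\,dt$ is right-invariant, and the Riemannian volume is $e^{-tQ}dx\,dt$.

A kernel $\kappa$ on $N$ acts on functions by $(\kappa f)(x)=\int f(xy)\kappa(y)\,dy$. Products of kernels are convolutions, and they correspond to composition of operators. Elements of the enveloping algebra $U(\n)$ are kernels supported at the identity, and they act as left-invariant differential operators. \textit{A single subscript on a kernel denotes dilation}: $\kappa_t$ is the push-forward of the distribution $\kappa$ by $\delta_t$. Thus $X_t=e^{t\alpha}X$ for $X\in\n$, and
\begin{equation}\label{homog}
d_t=e^{t\alpha}\,d\,e^{-t\alpha}.
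\end{equation}
For $I=(i_1,\ldots,i_b)$ we put $X^I=X^{i_1}\cdots X^{i_b}$ and $|I|=b$. Fix $c>0$ smaller than all eigenvalues of $\alpha$ on $\n$. Then
\begin{equation}\label{contr}
X^I_u=\sum_{|J|=|I|}c_{IJ}(t-u)\,X^J_t,\qquad |c_{IJ}(t-u)|\preceq e^{-c|I|(t-u)}\quad\text{for }u\leq t.
\end{equation}

An \textit{$\alpha$-space} is a finite-dimensional Hermitian space with an endomorphism $\alpha$ whose eigenvalues, again called weights, are real. A sequence indexed by $j\in\Z$ is \textit{rapid} if it is $O(e^{-M|j|})$ for every $M$, in every continuous seminorm.

\section{Convolution operators with closed range}\label{SecConv}

\subsection{An algebra of kernels}

Let $|x|$ be the distance from $x\in N$ to the identity for a left-invariant Riemannian metric, and put $\|\kappa\|_a=\int(1+|x|)^a|\kappa(x)|\,dx$. These norms are submultiplicative, and the seminorms $\|X^I\kappa\|_a$ define the topology of the Schwartz space $\Sc$. The maps $\delta_t$ with $t\leq0$ are uniformly Lipschitz, so $\|\kappa_t\|_a\preceq\|\kappa\|_a$ for $t\leq 0$. For general $t$, dilation distorts the seminorms at most exponentially in $|t|$. The subspace $\Sc_0$ is a closed ideal of $\Sc$, stable under dilations, derivatives and multiplication by polynomials.

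\begin{lemma}\label{division}
For every $b$ there are continuous linear maps $\kappa\mapsto\kappa^I$ of $\Sc_0$ such that $\kappa=\sum_{|I|=b}X^I\kappa^I$. The same holds with the factors in the opposite order. Moreover, for $\kappa,\eta\in\Sc_0$ the sequences $(\kappa\eta_j)$ and $(\eta_j\kappa)$ are rapid in $\Sc_0$, with bounds given by products of seminorms of $\kappa$ and $\eta$.
\end{lemma}

\begin{proof}
The Euclidean Fourier transform of $\kappa$ vanishes to infinite order at $0$. Dividing it by $|\xi|^2$, we write $\kappa$ as a sum of first partial derivatives of elements of $\Sc_0$. Each coordinate vector field is a combination of right-invariant fields with polynomial coefficients, and also of left-invariant fields. Transposing these identities gives the case $b=1$, and we iterate.

For $j\leq0$ we have $\kappa\eta_j=\sum_I(\kappa X^I_j)\eta^I_j$, which is $O(e^{-cb|j|})$ in every seminorm by \eqref{contr}. Taking adjoints gives the same bound for $\eta_j\kappa$. For $j>0$ we use $\kappa\eta_j=(\kappa_{-j}\eta)_j$ and $\eta_j\kappa=(\eta\kappa_{-j})_j$.
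\end{proof}

Let $\K$ be the Fr\'echet space of matrices $K=(K_{ij})_{i,j\in\Z}$ with entries in $\Sc_0$ such that $K_{i+1,j+1}=(K_{ij})_1$ and the sequence $(K_{0j})$ is rapid in $\Sc_0$. It is a $*$-algebra, and for every $\sigma\in\R$ the map
\begin{equation}\label{twist}
(K_{ij})\mapsto\bigl(e^{\sigma(i-j)}K_{ij}\bigr)
\end{equation}
is an algebra automorphism. We keep the notation $\K$ when the kernels take values in linear maps between finite-dimensional Hermitian spaces.

Consider the group $\Gamma=N\rtimes\Z\subset G$, with its right Haar measure, and view $f\in L^q(\Gamma)$ as a sequence of functions $f(j)\in L^q(N)$. The action $(Kf)(i)=\sum_jK_{ij}f(j)$ is the integral of the right translations by $(y,j)$ against the finite measure $K_{0j}(y)\,dy$. In this way $\K$ is a $*$-subalgebra of $L^1(\Gamma)$. It acts on every $L^q(\Gamma)$ and in every unitary representation of $\Gamma$. We denote by $\|K\|$ the operator norm on $L^2(\Gamma)$.

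The point of the next lemma is that $C$ does not depend on the seminorm.

\begin{lemma}\label{paths}
Let $\mathcal F\subset\K$ be finite. There is a constant $C$ such that, for every continuous seminorm $\nu$ on $\K$, every product of $m$ elements of $\mathcal F$ has $\nu$-seminorm at most $C_\nu C^m$.
\end{lemma}

\begin{proof}
We may take $\nu(K)=\sum_je^{M|j|}\|X^{I_0}K_{0j}\|_a$. The $(0,j)$ entry of the product is a sum, over paths $0=i_0,i_1,\ldots,i_m=j$, of convolutions of $m$ kernels. The $r$-th kernel is the dilate by $i_{r-1}$ of an entry $K_{0,i_r-i_{r-1}}$ with $K\in\mathcal F$. We call $i_{r-1}$ its \textit{scale}, and we absorb $X^{I_0}$ into the first kernel.

Fix a path. Let $T$ and $T-L$ be its largest and smallest scales, so that $0\leq T\leq L$ and $|j|\leq L+|i_m-i_{m-1}|$. Dilate all the kernels by $-T$ and call them $k^1,\ldots,k^m$. Their scales are now non-positive. Up to a constant, the contribution of the path to $\nu$ is at most
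\begin{equation}\label{contribution}
e^{M'L}\,e^{M|i_m-i_{m-1}|}\,\|k^1\cdots k^m\|_a,
\end{equation}
where $M'$ depends only on $\nu$.

Suppose that $L>0$, and choose a factor $k^u$ of scale $0$ and a factor $k^v=\eta_{-L}$ of scale $-L$. Assume $u<v$, the other case being symmetric, and write the product as $P\,k^u\mu\,k^vP'$. Lemma \ref{division} gives $k^v=\sum_{|I|=b}X^I_{-L}\eta^I_{-L}$. Moving $X\in\n$ to the left of the Dirac mass at $x$ turns it into $\Ad_xX$. Hence $\mu X^I=\sum_{|J|=b}X^J(p_{IJ}\cdot\mu)$ for fixed polynomials $p_{IJ}$. By \eqref{contr},
$$\|k^1\cdots k^m\|_a\preceq e^{-cbL}\,\|P\|_a\,\max_J\|k^uX^J\|_a\,\|\mu\|_{a'}\,\max_I\|\eta^I\|_a\,\|P'\|_a,$$
with $a'$ depending on $a$ and $b$. We take $b$ with $cb\geq M'$.

To each of $P$, $\mu$ and $P'$ (or to the whole product if $L=0$) we apply the inequality
$$\|k^1\cdots k^l\|_a\leq l^a\sum_{r}\|k^r\|_a\prod_{r'\neq r}\|k^{r'}\|_0,$$
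which follows from $1+|x_1\cdots x_l|\leq l\max_r(1+|x_r|)$. In each resulting term, all but at most seven of the kernels appear only through the $L^1$-norm of an entry of an element of $\mathcal F$. Therefore \eqref{contribution} is at most
$$C_\nu\, m^{C_\nu}\prod_{r=1}^mC_0\,e^{-|i_r-i_{r-1}|},$$
where $C_0$ depends only on $\mathcal F$. Summing over paths proves the lemma.
\end{proof}

\begin{lemma}\label{Wiener}
For $m\geq1$, let $P^{(m)}$ be a sum of at most $C^m$ products, each of at most $Cm$ elements of a fixed finite subset of $\K$. If $\|P^{(m)}\|$ decays exponentially, then $\sum_mP^{(m)}$ converges in $\K$.
\end{lemma}

\begin{proof}
A parametrix for a high power $u$ of $\sum_i(X^i)^2$ gives $1=u\eta+\eta'$, with $\eta,\eta'$ continuous and compactly supported. For an entry $\kappa=K_{0j}$ we get $\kappa=u(\eta\kappa)+\eta'\kappa$, where $\eta\kappa$ and $\eta'\kappa$ have $L^2$-norm $\preceq\|K\|$. Since $u$ acts as a differential operator with polynomial coefficients, the Hermite coefficients $c_{j,\beta}$ of $K_{0j}$ satisfy $|c_{j,\beta}|\preceq(1+|\beta|)^{C_1}\|K\|$ for a fixed $C_1$.

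The topology of $\K$ is defined by the norms $\sup_{j,\beta} e^{M|j|}(1+|\beta|)^M|c_{j,\beta}|$. Thus for every $\nu$ and $\epsilon\in(0,1)$ there is $\nu'$ with
$$\nu(K)\preceq\|K\|^{1-\epsilon}\nu'(K)^\epsilon.$$
By Lemma \ref{paths} we have $\nu'(P^{(m)})\preceq C_2^m$, with $C_2$ independent of $\nu'$. For small $\epsilon$ it follows that $\nu(P^{(m)})$ decays exponentially.
\end{proof}

\subsection{Independence of the exponent}

\begin{proposition}\label{regular}
Let $K\in\K$ and $1<q<\infty$. Then $K$ has closed range on $L^q(\Gamma)$ if and only if $KHK=K$ for some $H\in\K$.
\end{proposition}

\begin{proof}
If $H$ exists, the range of $K$ is the range of the idempotent $KH$, which is closed.

Conversely, if the range is closed, the open mapping theorem gives
\begin{equation}\label{closed}
|\langle Kf,g\rangle|\preceq\|Kf\|_{L^q}\,\|K^*g\|_{L^{q'}},\qquad \tfrac1q+\tfrac1{q'}=1.
\end{equation}
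We transfer this inequality to $L^2$ by the method of \cite{CW}. Apply it to $\sum\pm f_i$ and $\sum\pm g_i$, with the same random signs. By the H\"older and Khintchine inequalities, \eqref{closed} holds for functions with values in a Hilbert space.

Let $\sigma$ be a unitary representation of $\Gamma$. Since $\Gamma$ is amenable, it has a right F\o lner sequence $(F_m)$. For vectors $v,w$ take
$$f(\gamma)=|F_m|^{-1/q}\,1_{F_m}(\gamma)\,\sigma(\gamma)v,\qquad g(\gamma)=|F_m|^{-1/q'}\,1_{F_m}(\gamma)\,\sigma(\gamma)w.$$
By dominated convergence, applying $K$ to $f$ amounts to replacing $v$ by $\sigma(K)v$, up to an error that tends to $0$ in $L^q$. The same is true for $K^*$ and $g$. In the limit,
$$|\langle\sigma(K)v,w\rangle|\preceq\|\sigma(K)v\|\,\|\sigma(K)^*w\|.$$
This says that $\mathrm{dist}(v,\Ker\sigma(K))\preceq\|\sigma(K)v\|$. Taking the regular representation, we see that $K$ has closed range on $L^2(\Gamma)$.

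Normalize $K$ so that $\|K\|\leq1$. Then $\|(1-K^*K)^mK^*\|$ decays exponentially. By Lemma \ref{Wiener}, $H=\sum_{m\geq0}(1-K^*K)^mK^*$ belongs to $\K$. The operator $HK$ is the orthogonal projection onto $(\Ker K)^\perp$, so $KHK=K$.
\end{proof}

\subsection{A reproducing formula}

Fix $\varphi\in\Sc$ whose Euclidean Fourier transform equals $1$ near $0$, and put $\psi=\varphi-\varphi_1\in\Sc_0$. Then $\sum_j\psi_j=1$ strongly on $L^2(N)$. The next proof follows an idea of Coifman (see \cite{DJS}).

\begin{lemma}\label{reproducing}
There is $\vartheta\in\Sc_0$ such that $\sum_j\vartheta_j\psi_j\kappa=\kappa=\sum_j\kappa\vartheta_j\psi_j$ in $\Sc_0$, for every $\kappa\in\Sc_0$.
\end{lemma}

\begin{proof}
Let $\eta=\sum_{|l|\leq m}\psi_l$ and $\rho=\psi-\eta\psi$. By Lemma \ref{division}, $\rho\to0$ in $\Sc_0$ as $m\to\infty$. By the same lemma and the Cotlar--Stein lemma, we can fix $m$ so that $\sum_j\rho_j$ has norm less than $1$ on $L^2(N)$.

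Define $a:L^2(N)\to L^2(\Gamma)$ by $(af)(j)=\psi_jf$, and $b:L^2(\Gamma)\to L^2(N)$ by $bf=\sum_j\eta_jf(j)$. They are bounded, because $aa^*$ and $b^*b$ are given by matrices in $\K$. The operator $T=ba=1-\sum_j\rho_j$ is invertible, and $K=ab$ belongs to $\K$. Since $(1-K)^lK=a(1-T)^lb$, Lemma \ref{Wiener} shows that
$$H=aT^{-2}b=\sum_{l\geq0}(l+1)(1-K)^lK$$
belongs to $\K$. The identity $bHa=1$ reads $\sum_j\vartheta_j\psi_j=1$, where $\vartheta=\sum_i\eta_iH_{i0}\in\Sc_0$. The series in the statement converge in $\Sc_0$ by Lemma \ref{division}.
\end{proof}

For $s\in\R$ and an $\alpha$-space $E$ we define the \textit{analysis} and \textit{synthesis} operators on $E$-valued objects by
$$(\An\omega)(j)=e^{j(\alpha-s)}\psi_j\omega,\qquad \Sy f=\sum_je^{-j(\alpha-s)}\vartheta_jf(j).$$
They map $E\otimes\Sc_0$ to the rapid sequences in $E\otimes\Sc_0$ and back, and $\Sy\An=1$. By Lemma \ref{division} the matrix $\Pi=\An\Sy$ belongs to $\K$. If $E=\Lambda_{>s'}$ for some $s'$, then \eqref{homog} shows that $D=\An d\,\Sy$ also belongs to $\K$. We have
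$$\Pi^2=\Pi,\qquad \Pi D=D\Pi=D,\qquad D\circ D=0.$$
We write $D^k$ for the component of $D$ acting in degree $k$. If $E$ is kept fixed, a change of $s$ modifies $\Pi$ and $D$ by an automorphism \eqref{twist}.

\section{$L^p$-cohomology and Besov spaces}\label{SecBesov}

In this section $1<p<\infty$ and $s=Q/p$. We describe $L^pH^k(G)$ by currents on $N$. Such a description is due to Pansu when $s$ avoids the weights of $\Lambda$ \cite{PaS,Pa08}; see also \cite{BP,BR2}. We need it under the weaker assumption $s\notin W_{k-1}$.

\subsection{Currents}

Write a form on $G$ as $a+dt\wedge b$, where $a,b:N\times\R\to\Lambda$ are expressed in the left-invariant coframe of $N$. Its $L^p$-norm is equivalent to the norm of $e^{t(\alpha-s)}(a,b)$ in $L^p(N\times\R)$. The differential of $G$ is
$$d_G(a+dt\wedge b)=da+dt\wedge(\partial_ta-db).$$

For an $\alpha$-space $E$, let $\D(E)$ be the space of finite sums of distributions $\partial_t^mX^I_tf$ with $e^{t(\alpha-s)}f\in L^p(N\times\R;E)$. Multiplication by $e^{t(\alpha-s)}$ identifies it with the tensor product of $E$ and a fixed space of scalar distributions. Hence $\D$ is an exact functor. The complex $\D^*=\D(\Lambda)\oplus dt\wedge\D(\Lambda)$ consists of the currents whose coefficients, in a left-invariant coframe of $G$, are finite sums of left-invariant derivatives of functions in $L^p(G)$.

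The inclusion of the $L^p$-complex in $\D^*$ induces a bijection in cohomology. To see this, let $R_g$ denote right translation, choose a smooth probability density $\chi$ supported near $0$ in the Lie algebra of $G$, and put
$$\varrho=\int\chi(Y)R_{\exp Y}^*\,dY,\qquad h=\int\chi(Y)\int_0^1R^*_{\exp uY}\,\iota_Y\,du\,dY.$$
Then $\varrho$ maps $\D^*$ into the $L^p$-complex, $h$ preserves both $L^p$ and $\D^*$, and $\varrho-1=d_Gh+hd_G$ by Cartan's formula.

Let $\B(E)\subset\D(E)$ be the subspace of elements that do not depend on $t$. These are distributions on $N$.

\begin{lemma}\label{Besov}
\begin{enumerate}
\item[(i)] If $\omega\in\B(E)$ and $\kappa\in\Sc$, then $\bigl(e^{j(\alpha-s)}\kappa_j\omega\bigr)_j\in L^p(\Gamma;E)$.
\item[(ii)] If all weights of $E$ are at most $s$, then $\B(E)=0$.
\item[(iii)] If all weights of $E$ exceed $s$, then $\An$ is a bijection from $\B(E)$ onto the Banach space $\Pi L^p(\Gamma;E)$, with inverse $\Sy$. On such $\alpha$-spaces $\B$ is an exact functor.
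\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Integrate a representation of $\omega$ against a fixed bump function of $t-j$, and integrate by parts in $t$. For each $j$ this gives $\omega=\sum_IX^I_jf^I(j)$, with a fixed finite set of indices $I$ and with $\bigl(e^{j(\alpha-s)}f^I(j)\bigr)_j\in L^p(\Gamma;E)$. The $L^1$-norm of $\kappa_jX^I_j$ does not depend on $j$, and $(i)$ follows.

$(ii)$ Suppose $\omega\neq0$. The smallest $\alpha$-invariant subspace containing its values has a one-dimensional quotient, of some weight $w\leq s$, and the image $f$ of $\omega$ in this quotient is not zero. By $(i)$, $e^{j(w-s)}\|\varphi_jf\|_{L^p}\to0$ as $j\to-\infty$. This contradicts $\varphi_jf\to f$.

$(iii)$ Let $f\in L^p(\Gamma;E)$, and split the series $\Sy f$ at $j=t$. The part $j\geq t$, multiplied by $e^{t(\alpha-s)}$, lies in $L^p(N\times\R)$ by Young's inequality, because $e^{(t-j)(\alpha-s)}$ decays exponentially. In the part $j<t$ we write $\vartheta_j=\sum_{|I|=b}X^I_j\vartheta^I_j$ with $b$ large, and use \eqref{contr} and Young's inequality. Thus $\Sy f\in\B(E)$.

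For $\omega\in\B(E)$, part $(i)$ gives $\varphi_j\omega\to0$ as $j\to+\infty$. So $\omega=\sum_j\psi_j\omega$, and $\An$ is injective. Lemma \ref{reproducing} gives $\An\Sy\An\omega=\An\omega$, whence $\Sy\An=1$. Finally, $\B$ is left exact because $\D$ is. It preserves surjections because we can lift $\An\omega$ by any linear section and then apply $\Sy$.
\end{proof}

Therefore $\B(\Lambda)=\B(\Lambda_{>s})$, and $\An$ identifies this complex with
\begin{equation}\label{model}
\bigl(\Pi L^p(\Gamma;\Lambda^*_{>s}),\,D\bigr).
\end{equation}

\begin{lemma}\label{primitive}
Let $E$ have a single weight $w$, and let $b\in\D(E)$. There is an $E$-valued distribution $\beta$ with $\partial_t\beta=b$ and the following properties: if $w\neq s$, then $\beta\in\D(E)$; if $w=s$, then $X_t\beta\in\D(E)$ for every $X\in\n$.
\end{lemma}

\begin{proof}
We may assume that $b=X^I_tf$ with $e^{t(\alpha-s)}f\in L^p$. If $w<s$, take $\beta(t)=\int_{-\infty}^tb(u)\,du$, and use \eqref{contr} and Young's inequality. If $w\geq s$, take
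$$\beta(t)=\int_{-\infty}^t(1-\varphi_u)b(u)\,du-\int_t^{+\infty}\varphi_ub(u)\,du.$$
For every sufficiently large $r$, Lemma \ref{division} and \eqref{contr} give
$$(1-\varphi)X^I=\sum_{j<0}(\psi X^I_{-j})_j=\sum_{|J|=r}X^J\mu^J,\qquad \mu^J\in L^1(N).$$
Dilate this identity by $u$ and apply \eqref{contr} again. When $cr>w-s$, we find that the first integral belongs to $\D(E)$.

The kernels $\varphi_uX^I_u$ have constant $L^1$-norm, so the second integral belongs to $\D(E)$ if $w>s$. If $w=s$, it still converges uniformly on $N$, since these kernels map $L^p$ to $L^\infty$ with norm $\preceq e^{-uQ/p}$. Moreover $\|X_t\varphi_uX^I_u\|_{L^1}\preceq e^{-c(u-t)}$ for $u\geq t$, while $e^{(t-u)(\alpha-s)}$ grows at most polynomially. This gives $X_t\beta\in\D(E)$.
\end{proof}

\subsection{Non-critical and critical exponents}

We shall use the following consequence of the open mapping theorem: if a continuous map of Banach complexes induces a bijection on $H^k$, then this bijection is a homeomorphism.

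\begin{proposition}\label{boundary}
If $s\notin W_{k-1}$, then $L^pH^k(G)$ and $H^k\bigl(\B(\Lambda_{>s})\bigr)$ are isomorphic as topological vector spaces.
\end{proposition}

\begin{proof}
The estimates in Lemma \ref{Besov} show that $\varrho$ is continuous from $\B(\Lambda_{>s})$ to the $L^p$-complex. So it is enough to prove that $H^k(\B(\Lambda))\to H^k(\D^*)$ is bijective. We write $a^{(s)}$ for the component of weight $s$ of $a$.

\medskip
\underline{Surjectivity}. Let $a+dt\wedge b\in\D^k$ be closed, that is, $da=0$ and $\partial_ta=db$. By Lemma \ref{primitive}, after subtracting a coboundary we may assume that $b$ has pure weight $s$. The components of $a$ of weight less than $s$ are then independent of $t$, so they vanish. In weight $s$ we get
$$\dn a^{(s)}=0,\qquad \partial_ta^{(s)}=\dn b.$$
The image of $a^{(s)}$ in $\D(H^k(\Lambda_s))$ is independent of $t$, so it vanishes too. Hence $a^{(s)}=\dn \gamma$ with $\gamma\in\D(\Lambda_s^{k-1})$. After subtracting $d_G\gamma$ we have $a^{(s)}=0$, while $b$ still has pure weight $s$ and now satisfies $\dn b=0$.

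Since $H^{k-1}(\Lambda_s)=0$, we can write $b=\dn\gamma'$ with $\gamma'\in\D(\Lambda_s^{k-2})$. After adding $d_G(dt\wedge\gamma')$, all weights of $b$ exceed $s$. One more application of Lemma \ref{primitive} makes $b=0$, and then $a\in\B(\Lambda)$.

\medskip
\underline{Injectivity}. Let $\omega\in\B(\Lambda^k)$ be equal to $d_G(a+dt\wedge b)$, so that $da=\omega$ and $\partial_ta=db$. As before, we may assume that $b$ has pure weight $s$ and that all weights of $a$ are at least $s$. Then $\dn a^{(s)}=\omega^{(s)}=0$. Since $H^{k-1}(\Lambda_s)=0$, we may arrange as above that $a^{(s)}=0$ and $\dn b=0$.

Apply Lemma \ref{primitive} to $b$, with $E=\Lambda^{k-2}_s\cap\Ker\dn$. By \eqref{homog}, $d\beta=\sum_i\theta_i\wedge X^i\beta$ belongs to $\D(\Lambda)$. Thus $a-d\beta\in\B(\Lambda)$, and its differential is $\omega$.
\end{proof}

\begin{proposition}\label{critical}
If $s\in W_{k-1}$, then $L^pH^k(G)$ is not Hausdorff.
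\end{proposition}

\begin{proof}
After conjugation by $e^{t(\alpha-s)}$, the differential $d_G$ becomes the operator
$$\dn+\sum_i\theta_i\wedge X^i_t+dt\wedge(\partial_t+s-\alpha)$$
on $L^p(N\times\R)$. Suppose that its range in degree $k$ is closed. Then it satisfies \eqref{closed}, with $q=p$, on smooth compactly supported forms.

Test this inequality on the forms $\chi_me^{i\tau t}v$ and $\chi_me^{i\tau t}w$. Here $v,w$ are constant vectors, $\tau\in\R$, and $\chi_m$ is the indicator function of a right F\o lner set of $G$, mollified on the right by a fixed bump function. In $L^p$ and in the dual space, the left-invariant derivatives of $\chi_m$ are negligible compared with $\chi_m$. In the limit we find that the non-zero singular values of
$$d(\tau)=\dn+dt\wedge(i\tau+s-\alpha),$$
acting on $\Lambda^{k-1}\oplus dt\wedge\Lambda^{k-2}$, are bounded below independently of $\tau$. So the rank of $d(\tau)$ is constant.

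On the other hand, $a+dt\wedge b$ is in the kernel exactly when $\dn a=0$ and $(i\tau+s-\alpha)a=\dn b$. The dimension of the kernel is therefore
$$\dim\Lambda^{k-2}+\dim\Ker\bigl((i\tau+s-\alpha)|_{H^{k-1}(\n)}\bigr).$$
It jumps at $\tau=0$, a contradiction.
\end{proof}

\section{Torsion and vanishing}

\subsection{A Rockland-type condition}

For $\pi\in\widehat N_*$, the induced representation of $\Gamma$ acts on $\ell^2(\Z;\mathcal H_\pi)$. It sends $K\in\K$ to the matrix $\pi(K)=(\pi(K_{ij}))$.

Every irreducible unitary representation of $\Gamma$ that is non-trivial on $N$ is of this form, and $\Gamma$ is of type I. Both facts follow from Mackey's theory \cite{Mac}, because $N$ is of type I and $\Z$ acts freely on $\widehat N_*$ with a Borel fundamental domain. To check the last point, let $r(\pi)$ be the distance from $0$ to the Kirillov orbit of $\pi$. It is positive because the orbit is closed, and it is a Borel function by \cite{Br}. Moreover $r(\pi\circ\delta_j)$ tends to $0$ as $j\to-\infty$ and to $\infty$ as $j\to+\infty$. So the action is free, and the conditions $r(\pi)\leq1<r(\pi\circ\delta_j)$ for all $j>0$ define a fundamental domain.

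\begin{lemma}\label{smooth}
Let $\pi\in\widehat N_*$. Then $\An$ maps $E\otimes\pi^\infty$ continuously to the rapid sequences in $E\otimes\mathcal H_\pi$, the operator $\Sy$ maps these sequences continuously to $E\otimes\pi^\infty$, and $\Sy\An=1$.
\end{lemma}

\begin{proof}
The center of the image of $\n$ acts by scalars, so there is $Z\in\n$ with $\pi(Z)=i$. For $\kappa\in\Sc$, $j\geq0$ and every $b$,
$$\|\pi(\kappa_j)\|=\|\pi(\kappa_jZ^b)\|\leq\|\kappa Z^b_{-j}\|_{L^1}\preceq e^{-cbj}.$$
For $j\leq0$ and smooth $v$, the decay of $\pi(\psi_j)v$ follows from Lemma \ref{division} and \eqref{contr}. The assertion on $\Sy$ holds because $\|X^I\vartheta_j\|_{L^1}$ grows at most exponentially. Finally $v=\sum_j\pi(\psi_j)v$, so $\An$ is injective, and $\An\Sy\An=\An$ by Lemma \ref{reproducing}.
\end{proof}

\begin{proposition}\label{Rockland}
Let $\mathcal R$ be a family of elements of $\K$ with source $E$. Suppose that for every $\pi\in\widehat N_*$, the only rapid sequence $u$ with $\pi(\Pi)u=u$ and $\pi(K)u=0$ for all $K\in\mathcal R$ is zero. Then there is a finite set $F\subset\mathcal R$ such that
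$$\|f\|^2\preceq\sum_{K\in F}\|Kf\|^2\qquad\text{for all }f\in\Pi L^2(\Gamma;E).$$
\end{proposition}

\begin{proof}
Let $\mathfrak A$ be the unitization of $\mathrm{End}(E)\otimes C^*(\Gamma)$, and for finite $F\subset\mathcal R$ put
$$\Delta_F=(1-\Pi)^*(1-\Pi)+\sum_{K\in F}K^*K\ \in\ 1+\K.$$
It suffices to show that some $\Delta_F$ is invertible in $\mathfrak A$. Suppose that none is. Since invertibility is an open condition, Zorn's lemma gives a closed ideal $\mathfrak J$ that is maximal among those modulo which no $\Delta_F$ is invertible.

The elements $\Delta_F$ are positive and increase with $F$, so they generate a proper left ideal of $\mathfrak A/\mathfrak J$. This ideal is annihilated by a pure state. We obtain an irreducible representation $\sigma$ of $\mathfrak A$, vanishing on $\mathfrak J$, in which all the $\Delta_F$ have a common non-zero null vector. By maximality, $\Ker\sigma=\mathfrak J$. As $\sigma(\Delta_F)\neq1$, the representation $\sigma$ does not vanish on $\K$. So it comes from a representation of $\Gamma$ that is non-trivial on $N$, which is induced from some $\pi\in\widehat N_*$.

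Since $\Gamma$ is of type I, the image of $\sigma$ contains the compact operators \cite[Theorem 9.1]{Di}. By maximality again, some $\sigma(\Delta_F)$ is invertible modulo compact operators. Its kernel is then finite-dimensional and $0$ is isolated in its spectrum. Both properties persist when $F$ grows. We may thus assume that its kernel is the common kernel of all these operators. Let $P\neq0$ be the orthogonal projection onto it.

Put $T=1-\Delta_F/\|\Delta_F\|$. There is $r<1$ with $\|\sigma(T^m)-P\|\leq r^m$. Expanding $T^m$ and applying Lemma \ref{paths}, we get
$$\|P_{ij}\|\leq r^m+C_MC^me^{-M|i-j|}\qquad\text{for all }m\text{ and }M.$$
Take $m$ to be a large multiple of $|i-j|$, and then take $M$ larger still. This shows that $\|P_{ij}\|$ is rapid in $i-j$. Applying $P$ to a suitable sequence supported at one index gives a non-zero rapid sequence in the common kernel, contrary to the hypothesis.
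\end{proof}

\subsection{Proof of Theorem \ref{Main}}

By Proposition \ref{critical}, the conditions on $s$ in $(i)$ and $(ii)$ are necessary, and we assume them. By Proposition \ref{boundary} we may then work with the complex \eqref{model}. In particular, by Proposition \ref{regular}, $L^pH^k(G)$ is Hausdorff if and only if
\begin{equation}\label{inverse}
D^{k-1}HD^{k-1}=D^{k-1}\qquad\text{for some }H\in\K.
\end{equation}

\begin{proof}[Proof of $(i)$]
Write $D=D^{k-1}$ and suppose that \eqref{inverse} holds. Then $K=\Pi-HD$ satisfies $DK=0$. Let $v\in C_s^{k-1}(\pi^\infty)$ be a cocycle and let $u=\An v$. We have $\pi(K)u=u$, so by Lemma \ref{smooth}
$$v=\Sy\,\pi(K)u=\sum_j\pi(\omega^j)u(j),\qquad\text{where }\ \omega^j=\sum_ie^{-i(\alpha-s)}\vartheta_iK_{ij}.$$
The series for $v$ converges in $C_s^{k-1}(\pi^\infty)$. The columns of the matrix $\omega^j$ belong to $C_s^{k-1}(\Sc_0)$, and they are cocycles because $d\,\Sy K=\Sy DK=0$. Hence $v$ is liftable.

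Conversely, suppose that all cocycles are liftable. To each cocycle $\omega\in C_s^{k-1}(\Sc_0)$ associate the element $K^\omega\in\K$ given by
$$K^\omega_{ij}=e^{(i-j)(\alpha-s)}\psi_i\omega_j.$$
Its $j$-th column is $\An(e^{-j(\alpha-s)}\omega_j)$, and $e^{-j\alpha}\omega_j$ is a cocycle by \eqref{homog}. Therefore $\Pi K^\omega=K^\omega$ and $DK^\omega=0$.

Let $\mathcal R$ consist of $D$ and all the $(K^\omega)^*$, and let $u$ be a rapid sequence as in Proposition \ref{Rockland}. Then $v=\Sy u$ is a smooth cocycle and $u=\An v$. The equation $\pi(K^\omega)^*u=0$ shows that $u$ is orthogonal to $\An\pi(\omega)\xi$ for all $\omega$ and $\xi$. Since $v$ is liftable, $u$ is orthogonal to $\An v=u$, so $u=0$.

Proposition \ref{Rockland} thus applies. If $f\in\Pi L^2$ is orthogonal to $\Ker D\cap\Pi L^2$, then all the $(K^\omega)^*f$ vanish, and we get $\|f\|\preceq\|Df\|$. So $D$ has closed range on $L^2(\Gamma)$, and Proposition \ref{regular} gives \eqref{inverse}.
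\end{proof}

\begin{proof}[Proof of $(ii)$]
Let $1<q<\infty$.

\medskip
\underline{Claim}: The complex $(\Pi L^q,D)$ is exact in degree $k$, with $D^k$ of closed range, if and only if there are $H',H''\in\K$ such that in degree $k$
\begin{equation}\label{homotopy}
\Pi=D^{k-1}H'+H''D^k.
\end{equation}

Indeed, \eqref{homotopy} implies exactness and $D^k=D^kH''D^k$. Conversely, if the complex is exact and $D^k$ has closed range, Proposition \ref{regular} gives $J,J'\in\K$ with $D^{k-1}JD^{k-1}=D^{k-1}$ and $D^kJ'D^k=D^k$. The range of $\Pi(1-J'D^k)$ consists of cocycles, hence of coboundaries. Therefore $(1-D^{k-1}J)\Pi(1-J'D^k)=0$, and expanding gives \eqref{homotopy}. This proves the claim.

\medskip
If \eqref{homotopy} holds, every cocycle $v\in C^k_s(\pi^\infty)$ equals $d\,\Sy\,\pi(H')\An v$.

Conversely, suppose that all the complexes $C_s^*(\pi^\infty)$ are exact in degree $k$, and take $\mathcal R=\{D^k,(D^{k-1})^*\}$. A rapid sequence $u$ as in Proposition \ref{Rockland} has the form $\An\,dv'=\pi(D^{k-1})\An v'$. It is thus orthogonal to itself, so it vanishes. We obtain
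$$\|f\|^2\preceq\|D^kf\|^2+\|(D^{k-1})^*f\|^2\qquad\text{on }\Pi L^2(\Gamma;\Lambda^k_{>s}).$$
Hence $D^k$ is bounded below on the orthogonal complement of the cocycles in this space. Also $(D^{k-1})^*$ is bounded below on the cocycles, so $D^{k-1}$ maps onto them. We conclude by applying the claim with $q=2$ and then with $q=p$.
\end{proof}

\begin{proof}[Proof of $(iii)$]
Let $0<s<s'<Q$ with $[s,s']\cap W_{k-1}=\emptyset$, and form all the spaces $\B$ with the exponent $p=Q/s$. For $w\in(s,s']$, Lemma \ref{Besov} gives an exact sequence of Banach complexes
$$0\to\B(\Lambda_{>w})\to\B(\Lambda_{\geq w})\to\B(\Lambda_w)\to0.$$
The last complex has differential $\dn$. Its cohomology $\B(H^*(\Lambda_w))$ is Hausdorff, and it is zero in degree $k-1$. So $H^k(\B(\Lambda_{>w}))$ injects continuously into $H^k(\B(\Lambda_{\geq w}))$ with closed image. By the open mapping theorem it is homeomorphic to that image. Hence one of these two spaces is Hausdorff if and only if the other is.

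Removing the weights one at a time, we see that $L^pH^k(G)$ is Hausdorff if and only if \eqref{inverse} holds for the matrix $D$ built from the space $\Lambda_{>s'}$ and the parameter $s$. By \eqref{twist}, this is equivalent to the same condition with the parameter $s'$. The latter says that $L^{Q/s'}H^k(G)$ is Hausdorff.
\end{proof}

\begin{corollary}\label{Last}
For $2\leq k\leq\dim N$, the largest $p\in(1,\infty)$ with $L^pH^k(G)\neq0$ is $Q/\min W_{k-1}$.
\end{corollary}

\begin{proof}
Grade $\n$ by weights. The minimal graded free resolution of the trivial $U(\n)$-module has length $\dim N$, and its generators in degree $j$ have weights $W_j$. Hence these sets are non-empty for $0\leq j\leq\dim N$, and $\min W_j$ increases strictly from $0$ to $Q$. At $s=\min W_{k-1}$ the cohomology is non-zero by Proposition \ref{critical}.

Let $s<\min W_{k-1}$ and $\pi\in\widehat N_*$. The full complex $\Lambda\otimes\pi^\infty$ is acyclic, because for $Z\in\n$ with $\pi(Z)=i$ the Lie derivative along $Z$ is both invertible and null-homotopic. Its quotient by $C_s^*(\pi^\infty)$ is filtered with graded pieces $\Lambda_w\otimes\pi^\infty$, $w\leq s$, so it has no cohomology in degree $k-1$. Therefore $H^k(C_s^*(\pi^\infty))=0$, and Theorem \ref{Main}$(ii)$ applies.
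\end{proof}

\subsection{Proof of Theorem \ref{RankOne}}

Write $\n=\mathfrak v\oplus\mathfrak z$, where the summands have weights $1$ and $2$, and $\mathfrak z=0$ in the real case. By Theorem \ref{Main}$(i)$, it is enough to show that every cocycle $v$ of $C_s^*(\pi^\infty)$ is liftable, for all $s$ and all $\pi\in\widehat N_*$.

\medskip
\underline{Case 1}: $\mathfrak z$ acts by $i\lambda_0$, with $\lambda_0\in\mathfrak z^*\setminus\{0\}$.

Then $\pi$ is a Schr\"odinger representation of the Heisenberg group $N/\exp(\Ker\lambda_0)$. The graded automorphisms of $\n$ have open orbits in $\mathfrak z^*\setminus\{0\}$. So for $\lambda$ near $\lambda_0$ we can choose graded automorphisms $g(\lambda)$, depending smoothly on $\lambda$, with $\lambda_0\circ g(\lambda)=\lambda$ and $g(\lambda_0)=1$. The pull-back $v(\lambda)=(g(\lambda)^*\otimes1)v$ is a cocycle of the truncated complex of $\pi\circ g(\lambda)$.

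Choose a smooth unit vector $\xi$ and a bump function $\chi$ supported near $\lambda_0$, with $\chi(\lambda_0)=1$. Put
$$\omega(x)=\int_{\mathfrak z^*}\chi(\lambda)\,\bigl\langle v(\lambda),\pi(g(\lambda)x)\xi\bigr\rangle\,d\lambda\ \in\Lambda_{>s}.$$
Matrix coefficients of smooth vectors are Schwartz functions on $\mathfrak v$, and the integrand depends on $z\in\mathfrak z$ through $e^{-i\lambda(z)}$. As $0\notin\mathrm{supp}\,\chi$, we get $\omega\in C_s^*(\Sc_0)$. Taking matrix coefficients intertwines a representation with left convolution, so $d\omega=0$. Fourier inversion in $z$ and the orthogonality relations \cite[Chapter 1]{Fo} show that $\pi(\omega)\xi$ is a non-zero multiple of $v$.

\medskip
\underline{Case 2}: $\pi$ is a non-trivial character.

Let $\g$ be the complexified Lie algebra of the isometry group of $M$. Let $\mathfrak I\subset U(\n)$ be the annihilator of a non-trivial unitary character. We use the following theorem of Kostant and Lynch \cite{Ko78,Ly}:
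\begin{quote}
\textit{The functor $V\mapsto V/\mathfrak IV$ is exact on $\g$-modules that are finitely generated over $U(\n)$.}
\end{quote}
We recall why it holds here. The character is given by the Killing form and an imaginary multiple of a non-zero real vector in the restricted root space opposite to $\mathfrak v$. This vector belongs to an $\mathfrak{sl}_2$-triple whose semisimple element has eigenvalues in $\{0,\pm2,\pm4\}$, the negative part being $\n\otimes\C$. For such an even triple, taking vectors killed by $\mathfrak I$ is exact on $\g$-modules in which every vector is killed by a power of $\mathfrak I$ \cite{Sk,GG}. Moreover, $V\mapsto\bigcup_m(V/\mathfrak I^mV)^*$ is exact by the Artin--Rees property of $U(\n)$ \cite{McC}, and it takes values in this category for the inverse character. The composite of the two functors is $V\mapsto(V/\mathfrak IV)^*$.

Now identify $C_s^*(U(\n))$ with the complex of currents of weight greater than $s$ that are supported at the identity of $N\subset\partial M$. The Lie algebra $\g$ acts on $\partial M$ by vector fields that preserve the horizontal distribution, and hence the weight filtration. So $C_s^*(U(\n))$ is a complex of $\g$-modules. Up to sign, $\n$ acts on it by right multiplication on $U(\n)$. Its terms are therefore finitely generated over the Noetherian ring $U(\n)$.

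By the theorem above, tensoring with the character $\pi$ commutes with taking kernels. Thus $v=\pi(u)$ for some cocycle $u\in C_s^*(U(\n))$. Choose $\kappa\in\Sc_0$ with $\pi(\kappa)=1$. Then $u\kappa$ is a cocycle of $C_s^*(\Sc_0)$, and it lifts $v$. \qed

\section{Construction of cohomology classes from Diophantine equations}

In this section we prove Theorem \ref{Diophantine}.

\subsection{An operator on the Heisenberg group}

We first express a Diophantine equation through the spectrum of commuting harmonic oscillators. This device appears, for another purpose, in \cite{Ki}.

By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, there is a polynomial $F_0\in\Z[\nu_2,\ldots,\nu_m]$ such that $A$ is the set of values of $\nu_2$ at the integer zeros of $F_0$. Choose an integer $b>\max(1,\deg F_0)$, to be taken large, and put
$$F(a,\nu)=\nu_1^{2b}+(a-\nu_2)^2+F_0(\nu_2,\ldots,\nu_m)^2.$$
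If $a\in A$, then $F(a,\cdot)$ has a zero in $\Z^m$. For every other real $a$, it has a positive lower bound on $\Z^m$.

Let $\widetilde F$ be the product of the $2^m$ transforms of $F$ under the group generated by the involutions $\nu_i\mapsto-1-\nu_i$. The same alternative holds for $\widetilde F(a,\cdot)$ on $\N^m$, where $\N=\{0,1,\ldots\}$. By symmetry, $\widetilde F$ is a polynomial of degree $r=2^mb$ in the variables $(2\nu_i+1)^2$, with coefficients in $\mathbb Q[a]$.

Let $H$ be the Heisenberg group whose Lie algebra $\h$ has basis $U_1,V_1,\ldots,U_m,V_m,Z$, with $[U_i,V_i]=Z$. (These subscripts are only indices.) Give $U_i,V_i$ weight $1$ and $Z$ weight $2$. In the Schr\"odinger representation $\pi_\lambda$, where $Z$ acts by $i\lambda\neq0$, the commuting elements $\mathcal L_i=-U_i^2-V_i^2$ act on the Hermite basis $(h_\nu)_{\nu\in\N^m}$ by $(2\nu_i+1)|\lambda|$.

In $\widetilde F$, replace $(2\nu_i+1)^2$ by $-\mathcal L_i^2/Z^2$, and multiply by $(-Z^2)^r$. We obtain a real, formally symmetric element $P_a\in U(\h)$, homogeneous of weight $\ell=4r$, such that
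\begin{equation}\label{eigen}
\pi_\lambda(P_a)h_\nu=\lambda^{2r}\widetilde F(a,\nu)\,h_\nu.
\end{equation}
In the Poincar\'e--Birkhoff--Witt basis, the coefficients of $P_a$ lie in $\mathbb Q[a]$, and the coefficient of $U_1^\ell$ is a non-zero constant.

\begin{lemma}\label{Heisenberg}
If $a\in A$, then $P_a$ annihilates a non-zero Schwartz function on $H$. If $a\notin A$, then every tempered distribution annihilated by $P_a$ is a polynomial in the central variable $z$.
\end{lemma}

\begin{proof}
Let $\Sc_*$ be the space of Schwartz functions whose Fourier transform in $z$ vanishes for $\lambda$ outside a compact subset of $\R\setminus\{0\}$. By the special Hermite expansion \cite[Chapter 1]{Fo}, its elements are exactly the functions
$$\sum_{\nu,\nu'}\int c_{\nu\nu'}(\lambda)\,\langle\pi_\lambda(\cdot)h_\nu,h_{\nu'}\rangle\,d\lambda.$$
Here the coefficients $c_{\nu\nu'}$ are unique, smooth, and supported in a common compact subset of $\R\setminus\{0\}$. Together with all their derivatives, they decay faster than any power of $|\nu|+|\nu'|$. The operator $P_a$ multiplies $c_{\nu\nu'}$ by the eigenvalue in \eqref{eigen}. This proves the first assertion.

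If $a\notin A$, the lower bound on $\widetilde F$ shows that $P_a\Sc_*=\Sc_*$. A tempered solution is then orthogonal to $\Sc_*$, so its Fourier transform in $z$ is supported on $\{\lambda=0\}$.
\end{proof}

\subsection{The groups}

Let $\mathfrak m_a$ be the quotient of the real enveloping algebra of $\h$ by the span of $P_a$ and of all monomials of weight greater than $\ell$. It is a graded left $\h$-module, and we denote the class of $u$ by $\bar u$. The monomials of weight at most $\ell$ other than $U_1^\ell$ form a basis of $\mathfrak m_a$. In this basis $\h$ acts with coefficients in $\mathbb Q[a]$. Regard $\mathfrak m_a$ as an abelian Lie algebra and define
$$\n_a=(\h\ltimes\mathfrak m_a)\times\R\times\R^{k-2},$$
with coordinates $y_0$ and $y_1,\ldots,y_{k-2}$ on the last two factors.

Put $L=\ell+3$. The diagonal derivation $\alpha$ is defined by the following weights:
\begin{itemize}
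\item $1$ and $2$ on $\h$, as above;
\item $L+i$ on $\bar u\in\mathfrak m_a$, if $u$ has weight $i\leq\ell$;
\item $\ell+\frac12$ in the direction $y_0$;
\item a number $\mu$, chosen below, in the directions $y_1,\ldots,y_{k-2}$.
\end{itemize}
Let $Q_0$ be the sum of the weights of the first three types, and put
$$s_0=L+\ell+\tfrac12-\epsilon,$$
where $\epsilon\in(0,\frac12)$ is rational. All weights of the first three types are smaller than $s_0$, and $L<s_0<2L$. Hence $Q_0/s_0>\frac12\dim\mathfrak m_a$, which tends to infinity with $b$.

If $k\geq3$, the exponent $p$ is given, and we set
$$\mu=\frac{Q_0-ps_0}{(p-1)(k-2)}.$$
We take $b$ so large that $\mu\geq2s_0$ for every $\epsilon$. If $k=2$, we set $p=Q_0/s_0$, so that $1<p<Q_0/L$. In both cases
$$s=Q/p=s_0+(k-2)\mu,$$
and we can now fix $\epsilon$ so that
\begin{equation}\label{small}
\epsilon\ell<2/p.
\end{equation}

\subsection{Proof of Theorem \ref{Diophantine}}

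All weights of $\Lambda^{k-1}$ are smaller than $s$. By Proposition \ref{boundary}, $L^pH^k(G_a)$ is the space of closed elements of $\B(\Lambda^k_{>s})$. In particular it is Hausdorff.

A monomial $k$-form that omits one of $dy_1,\ldots,dy_{k-2}$ has weight at most $(k-3)\mu+3s_0\leq s$. So the $k$-currents of weight greater than $s$ are those of the form
$$\Omega=dy_1\wedge\cdots\wedge dy_{k-2}\wedge(dy_0\wedge\beta+\gamma),$$
where $\beta$ takes values in $\mathfrak m_a^*$, and $\gamma$ takes values in the part of $\Lambda^2(\h\ltimes\mathfrak m_a)^*$ of weight greater than $L+\ell$. Let $d'$ be the differential along $\h\ltimes\mathfrak m_a$. Then $\Omega$ is closed if and only if
\begin{equation}\label{system}
\partial_{y_0}\gamma=d'\beta,\qquad d'\gamma=0.
\end{equation}

The form $d'\beta$ vanishes on $\Lambda^2\h$, and its components on $\Lambda^2\mathfrak m_a$ have weight at least $2L$. For $X\in\h$ we have
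$$d'\beta(X,\bar u)=X\beta(\bar u)-\beta(\overline{Xu}).$$
Put $f=\beta(\bar1)$. It follows by induction on the weight of $u$ that all weights of $d'\beta$ exceed $L+\ell$ if and only if
\begin{equation}\label{jets}
\beta(\bar u)=uf\quad\text{for every }u\in U(\h)\text{ of weight at most }\ell.
\end{equation}
For a given distribution $f$ on $N_a$, formula \eqref{jets} defines a form $\beta$ exactly when $P_af=0$.

\begin{proposition}\label{exists}
If $a\in A$, then $L^pH^k(G_a)\neq0$.
\end{proposition}

\begin{proof}
Write the points of $N_a$ as $x'h$, with $x'\in\mathfrak m_a\times\R^{k-1}$ and $h\in H$. These are polynomial coordinates, in which the left-invariant fields of $\h$ act only on $h$. Let $g(x'h)=g'(x')g''(h)$, where $g''$ is given by Lemma \ref{Heisenberg} and $g'$ is a non-zero Schwartz function orthogonal to all polynomials. Then $g\in\Sc_0$ and $P_ag=0$.

Define $\beta'(\bar u)=ug$ for $u$ of weight at most $\ell$. The forms $\beta=\partial_{y_0}\beta'$ and $\gamma=d'\beta'$ have the required weights and satisfy \eqref{system}. They give a non-zero closed form $\Omega$ with coefficients in $\Sc_0$.

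It remains to see that $\Omega\in\B(\Lambda^k_{>s})$. On $\{t\leq0\}$, the function $e^{t(\alpha-s)}\Omega$ is in $L^p$. On $\{t\geq0\}$, we use Lemma \ref{division} to write its coefficients as sums of left-invariant derivatives of high order of Schwartz functions, and we apply \eqref{contr} with $u=0$.
\end{proof}

For the converse we must exclude solutions of $P_af=0$ that are polynomial along the center of $H$. This center is not normal in $N_a$ and $f$ is only a distribution, so an estimate is needed.

\begin{proposition}\label{none}
If $a\notin A$, then $L^pH^k(G_a)=0$.
\end{proposition}

\begin{proof}
Let $\Omega\in\B(\Lambda^k_{>s})$ be closed. By \eqref{system} and \eqref{jets}, we have $P_af=0$. The distribution $f$ is a coefficient of $\Omega$ of weight $s+\epsilon$. Lemma \ref{Besov} therefore gives $\|\kappa_jf\|_{L^p}\preceq e^{-\epsilon j}$ for every $\kappa\in\Sc$.

For an integer $J\geq0$, write $f=\varphi_{-J}f+\sum_{j<-J}\psi_jf$, and use $\psi=\sum_iX^i\psi^i$. Since $\alpha$ is diagonal with weights at least $1$, we obtain
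\begin{equation}\label{split}
f=g^0+\sum_{i=1}^nX^ig^i,\qquad\|g^0\|_{L^p}\preceq e^{\epsilon J},\qquad\|g^i\|_{L^p}\preceq e^{-(1-\epsilon)J}\quad(i\geq1).
\end{equation}

Fix a test function $\eta$ on $N_a$, and consider the smooth function on $H$
$$\Phi(h)=\int_{N_a} f(xh)\,\eta(x)\,dx.$$
It satisfies $P_a\Phi=0$. Because $H$ is a closed subgroup, H\"older's inequality shows that the same formula defines a bounded map $L^p(N_a)\to L^p(H)$. Integration by parts gives
$$\int(X^ig^i)(xh)\,\eta(x)\,dx=-\int g^i(xh)\,\bigl((\Ad_hX^i)\eta\bigr)(x)\,dx.$$

For $R\geq1$, let $B_R\subset H$ be the box where the horizontal coordinates are at most $R$ in absolute value and $|z|\leq R^2$. The action of $H$ raises weights by at most $\ell$, so $\|\Ad_h\|\preceq R^\ell$ on $B_R$. Take $e^J$ comparable to $R^\ell$ in \eqref{split}. We get
$$\|\Phi\|_{L^p(B_R)}\preceq e^{\epsilon J}+R^\ell e^{-(1-\epsilon)J}\preceq R^{\epsilon\ell}.$$

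In particular $\Phi$ is tempered, so it is a polynomial in $z$ by Lemma \ref{Heisenberg}. Suppose that $\Phi\neq0$. Its leading coefficient is bounded away from zero on some small horizontal ball, which gives $\|\Phi\|_{L^p(B_R)}\succeq R^{2/p}$ for large $R$. This contradicts \eqref{small}. Hence $\Phi=0$ for every $\eta$, that is, $f=0$.

Now $\beta=0$ by \eqref{jets}, and $\partial_{y_0}\gamma=0$ by \eqref{system}. The direction $y_0$ is central, so each $\varphi_j\gamma$ is an $L^p$ function independent of $y_0$, and it must vanish. Letting $j\to-\infty$ we get $\gamma=0$, and so $\Omega=0$.
\end{proof}

Propositions \ref{exists} and \ref{none} complete the proof of Theorem \ref{Diophantine}.

\end{document}
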